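\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rk}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\def\pf{\noindent{\bf Proof. }}
\def\qed{\hfill$\square$\medskip}
\def\R{\mathbb{R}}
\def\F{{\cal F}}
\def\G{{\cal G}}
\def\Oo{{\cal O}}
\def\e{\varepsilon}
\def\p{\varphi}
\def\o{\omega}
\def\s{\sigma}
\def\g{\gamma}
\def\La{\Lambda}
\def\pa{\partial}
\def\tr{{\rm tr}\,}
\def\one{1_{z>0}}

\begin{document}
\title{Diffusions as functions of a Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Summary.} We study when a uniformly elliptic diffusion is a nonanticipating function of some white noise. For uniformly continuous coefficients, this happens if and only if its own filtration is Brownian, and if and only if it is cosy in the sense of Tsirelson. In every dimension $d\geq2$, a modulus of continuity $o(\sqrt r)$ is sufficient and a modulus $O(\sqrt r)$ is not. The usual It\^o equation, in contrast, can fail to have a strong solution for every H\"older exponent less than one. On the line we give a capacity criterion for pathwise uniqueness, which is also necessary under an angle condition on the noise.

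\bigskip
\noindent{\bf Keywords:} Strong solution, pathwise uniqueness, Brownian filtration, cosiness, coupling, flow of maps, Dirichlet form.

\medskip
\noindent{\bf AMS subject classifications:} 60H10, 60G44, 60J60, 31C25.

\section*{Introduction.}

A diffusion is specified by its generator. This paper asks whether it can be built, without further randomness, from a white noise.

When the noise is prescribed, the answer may be negative. Le Jan and Raimond \cite{lr} attach to a non-Lipschitz S.D.E. its statistical solution, which is the law of the position given the noise. For Sobolev vector fields they find a phase diagram that tells whether this law is a Dirac mass or splits. Splitting is the source of anomalous dissipation in turbulent transport \cite{dgp}, and strong existence has recently been disproved for some well-known square-root equations as well \cite{sbm,hu,ne}. In the Sobolev flows, however, each particle is a Brownian motion, so the failure is due to the choice of the noise. Two problems remain: to decide when the diffusion itself is an obstacle, and to find a general criterion for a prescribed noise.

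On the first problem, non-Brownian filtrations have been obtained from a path-dependent drift \cite{dfst}, from a path-dependent time change \cite{es}, and from Walsh's Brownian motion \cite{ts}. The last paper introduced a necessary condition called cosiness. A self-coupling condition of this kind is also sufficient in discrete time, by Vershik's theory (see \cite{es2}), and for filtrations that are Brownian after time zero \cite{em}. We prove that cosiness is sufficient for uniformly elliptic diffusions with uniformly continuous coefficients, in all dimensions (theorem 2.1). Such a diffusion is therefore either generated by one of its own Brownian motions, or not a solution adapted to any white noise.

We then locate the boundary between the two cases. The filtration is Brownian whenever the diffusion matrix has modulus $o(\sqrt r)$ (theorem 3.1). For $d\geq2$ this fails for an explicit $\frac12$-H\"older matrix (theorem 3.2). The exponent of Yamada and Watanabe \cite{yw} is thus critical in every dimension, provided the noise may be changed. The proviso is needed: for each $\alpha<1$ we give an $\alpha$-H\"older function $s\geq1$ such that $dX=s(X)dB$ has no strong solution when $d\geq2$. For exponents larger than $\frac12$, we also construct a square root of the diffusion matrix for which pathwise uniqueness holds (theorem 4.1).

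On the second problem, many sufficient conditions are known on the line \cite{yw,na,lg,cj,pr}, and so are Barlow's counterexamples \cite{ba}. We prove that pathwise uniqueness holds when the diagonal has zero conductance for an explicit symmetric Dirichlet form (theorem 5.3). The converse holds under an angle condition. It covers all uniformly continuous covariances with a Brownian one-point motion, and all equations $dX=v(X)dB+dB'$ with $v$ bounded and measurable. One consequence is that there are arbitrarily rough coefficients for which pathwise uniqueness holds. For a single driving Brownian motion we do not prove necessity in general. In that case we obtain an exact answer for Weierstrass coefficients, and we show that no other noise can do better than the natural one. Drifts and degenerate coefficients are not treated.

Several tools are borrowed. Decorrelating the noise by the Ornstein--Uhlenbeck semigroup is the device of \cite{ts} and of section 9 of \cite{lr}. Mirror couplings come from \cite{lro}. A Bellman equation for couplings, and the optimality of the synchronous coupling on the line, appear in \cite{bt}. The category argument imitates the Burton--Rothstein method of ergodic theory. Lemma 3.3 descends from the argument of \cite{ba}, and corollary 6.2 adapts a construction of Shepp \cite{sh}.

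\section{Realizations and couplings.}

Let $a$ be a Borel map from $\R^d$ to the symmetric matrices, with $\La^{-1}I\leq a\leq\La I$, and let $\s=a^{1/2}$. The maps $a$ and $\s$ have the same modulus of continuity up to a constant. An {\em $a$-diffusion} from $x$, in a given filtration, is a continuous martingale $X$ with $X_0=x$ and $d\langle X\rangle_t=a(X_t)dt$. We always assume that $a$ is uniformly continuous or that $d=1$. The diffusion then exists and is unique in law \cite{sv}. Filtrations satisfy the usual conditions. The letters $K$ and $c$ denote positive constants that may change from line to line.

A white noise is a cylindrical Brownian motion $W$ on a separable Hilbert space $H$. A square root of $a$ is a Borel map $v$ from $\R^d$ to the operators $H\to\R^d$ such that $vv^*=a$. The S.D.E.
\begin{equation}\label{sde} dX_t=v(X_t)\,dW_t \end{equation}
has weak solutions, which are $a$-diffusions. By \cite{yw}, pathwise uniqueness implies that they are strong. The covariance function of the noise is $C(x,y)=v(x)v(y)^*$.

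\begin{defi} The diffusion from $x$ has a {\rm strong realization} if there is an $a$-diffusion from $x$ in the filtration of some white noise. Its filtration is {\rm Brownian} if the natural filtration of $X$ is that of a $d$-dimensional Brownian motion.
\end{defi}

A strong solution of (\ref{sde}), for any $v$, is a strong realization. Path-dependent square roots are allowed too.

\begin{defi} Let $0\leq\rho<1$. A {\rm $\rho$-coupling} is a pair $(X,Y)$ of $a$-diffusions from $x$, in the same filtration, such that
$$d\langle X,Y\rangle_t=\s(X_t)\kappa_t\s(Y_t)\,dt$$
with $\kappa_t$ a matrix of operator norm at most $\rho$. The diffusion is {\rm cosy} if there is a sequence of $\rho_n$-couplings along which $E|Y_t-X_t|^2\to0$ for every $t$.
\end{defi}

The covariance matrix of a $\rho$-coupling has its eigenvalues in $[(1-\rho)/\La,2\La]$. We write $Z=Y-X$, $d\langle Z\rangle_t=\Sigma_tdt$ and
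$$J(X,Y)=E\int_0^\infty e^{-t}\phi(Z_t)\,dt,\qquad\phi(z)=\frac{|z|^2}{1+|z|^2}.$$
Along a sequence of martingales $Z$ starting from 0, with $\Sigma$ uniformly bounded, the following are equivalent: $J\to0$; $E|Z_t|^2\to0$ for all $t$; $Z\to0$ locally uniformly in probability. Indeed the fourth moments are bounded, $E|Z_t|^2$ increases with $t$, and Doob's inequality applies.

\begin{prop}\label{cosy} A diffusion with a strong realization is cosy. If (\ref{sde}) has a strong solution from $x$, there are $\rho$-couplings with $d\langle X,Y\rangle_t=\rho\,C(X_t,Y_t)dt$ and $E|Z_t|^2\to0$ as $\rho\to1$.
\end{prop}

\pf By martingale representation, $X=x+\int A_t(W)dW_t$ with $AA^*=a(X)$. Let $W'$ be an independent white noise and put
\begin{equation}\label{ou} W^\rho=\rho W+\sqrt{1-\rho^2}\,W'. \end{equation}
Let $Y$ be the same functional of $W^\rho$ as $X$ is of $W$. Then $d\langle X,Y\rangle=\rho A(W)A(W^\rho)^*dt$, so $(X,Y)$ is a $\rho$-coupling. If $X_t^{(n)}$ is the $n$-th Wiener chaos of $X_t$, then $E|Z_t|^2=2\sum_n(1-\rho^n)E|X^{(n)}_t|^2$, which tends to 0. \qed

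\section{Construction of a generating Brownian motion.}

Let $X$ be an $a$-diffusion from $x$, let $\F$ be its natural filtration and let $B=\int\s(X)^{-1}dX$. Let $\Oo$ be the set of $\F$-predictable processes with values in the orthogonal group. It is a complete metric space for the distance of $L^2(e^{-t}dt\otimes P)$. For $O\in\Oo$, the process $\beta^O=\int O\,dB$ is an $\F$-Brownian motion.

\begin{theo}\label{main} Assume that $a$ is uniformly continuous. For each $x$, the following are equivalent.

a) The diffusion has a strong realization.

b) The diffusion is cosy.

c) Its filtration is Brownian.

\noindent When they hold, $\beta^O$ generates $\F$ for every $O$ in a dense $G_\delta$ subset of $\Oo$.
\end{theo}

Clearly c) implies a), and a) implies b) by proposition \ref{cosy}. Assume b). We first show that a small rotation of $B$ allows the solution of a Lipschitz equation to follow $X$.

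\begin{lem}\label{track} There are $R^n\to I$ in $\Oo$ and bounded Lipschitz maps $\s_n$ such that the solutions of
$$Y^n_t=x+\int_0^t\s_n(Y^n_s)\,d\beta^{R^n}_s$$
converge to $X$ locally uniformly in probability.
\end{lem}

\pf Fix $\e>0$ and a $\rho$-coupling with $J\leq\e$. Let $U_M$ be the ball of $\R^{2d}$ with centre $(x,x)$ and radius $M$, and let $\tau$ be the exit time from $U_M$. Choose $M$ so that $Ee^{-\tau}\leq\e$ for every continuous martingale starting from $(x,x)$ with covariance at most $2\La I$.

Let $\bar\s$ be a mollification of $\s$ and $\delta=\sup|\bar\s-\s|$. For $\|\kappa\|\leq\rho$, set
$$L^\kappa=\frac12\tr\left[\begin{pmatrix}\bar\s(y_1)^2&\bar\s(y_1)\kappa\bar\s(y_2)\\ \bar\s(y_2)\kappa^*\bar\s(y_1)&\bar\s(y_2)^2\end{pmatrix}D^2\right].$$
These operators are uniformly elliptic and have smooth coefficients. By the Evans--Krylov theorem (\cite{gt}, theorem 17.18), the problem
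\begin{equation}\label{bell} u-\min_{\|\kappa\|\leq\rho}L^\kappa u=\phi(y_2-y_1)\ \hbox{ in }U_{2M},\qquad u=0\ \hbox{ on }\pa U_{2M} \end{equation}
has a solution of class $C^2$ in $U_{2M}$, and $0\leq u\leq1$.

We use two estimates. The first is Caffarelli's interior $W^{2,p}$ estimate for concave operators (\cite{cc}, theorem 7.1). It bounds $\|D^2u\|_{L^{2d}(U_M)}$ in terms of $M$, the ellipticity constants and the modulus of continuity of the coefficients, hence independently of the mollification. The second is Krylov's estimate (\cite{kr}, chapter 2): a martingale in $\R^{2d}$ whose covariance has its eigenvalues in $[(1-\rho)/\La,2\La]$ satisfies
$$E\int_0^\tau|h(X_t,Y_t)|\,dt\leq K\|h\|_{L^{2d}(U_M)}.$$
Suppose that the covariance of such a martingale differs by $O(\delta)$ from the matrix of $L^{\kappa_t}$. The two estimates and It\^o's formula give
\begin{equation}\label{ito} \left|u(x,x)-E\int_0^\tau e^{-t}(u-L^{\kappa_t}u)(X_t,Y_t)\,dt\right|\leq\e+K\delta, \end{equation}
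where $K$ does not depend on the mollification. We choose $\bar\s$ so that $\delta\leq\e$ and $K\delta\leq\e$.

By (\ref{bell}), $u-L^\kappa u\leq\phi$ for all $\kappa$. Applying (\ref{ito}) to the given $\rho$-coupling, we get $u(x,x)\leq3\e$.

Since $D^2u$ is continuous and $L^\kappa$ is affine in $\kappa$, a partition of unity provides a continuous function $\kappa$ on $\R^{2d}$, of norm at most $\rho$, such that $u-L^\kappa u\geq\phi-\e$ on $U_M$. By (\ref{ito}) again, any continuous martingale $(X,Y)$ starting from $(x,x)$ with
\begin{equation}\label{lim}\begin{gathered} d\langle X\rangle=a(X)dt,\qquad d\langle Y\rangle=\bar\s(Y)^2dt,\\ d\langle X,Y\rangle=\s(X)\kappa(X,Y)\bar\s(Y)dt \end{gathered}\end{equation}
satisfies $J(X,Y)\leq7\e$.

We now approximate such a pair inside the filtration $\F$. By the singular value decomposition, a matrix of norm at most 1 is a convex combination of $2^d$ orthogonal matrices. The matrices and weights can be chosen in a Borel way. Fix $h>0$, and define $R\in\Oo$ and $Y=x+\int\bar\s(Y)R\,dB$ successively on the intervals $(jh,(j+1)h]$. On each interval, $R^*$ runs through the matrices of the decomposition of $\kappa(X_{jh},Y_{jh})$, spending at each a time proportional to its weight. Thus
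$$d\langle X,Y\rangle=\s(X)R^*\bar\s(Y)dt,\qquad \frac1h\int_{jh}^{(j+1)h}R_t^*\,dt=\kappa(X_{jh},Y_{jh}).$$
The laws of $(X,Y)$ are tight as $h\to0$. Because $\s$, $\bar\s$ and $\kappa$ are bounded and continuous, every limit is a martingale satisfying (\ref{lim}). Hence $J(X,Y)\leq8\e$ for small $h$.

Letting $\e\to0$, we obtain $R^n$, $\s_n$ and $Y^n$ such that $\s_n\to\s$ uniformly and $Y^n\to X$. Finally,
$$E\int_0^T|\s_n(Y^n_t)R^n_t-\s(X_t)|^2dt=E|Y^n_T-X_T|^2\longrightarrow0.$$
As $\s_n(Y^n)\to\s(X)$ and $\s(X)^{-1}$ is bounded, $R^n\to I$. \qed

\noindent{\bf Proof that b) implies c).} For integers $T,k\geq1$, let ${\cal U}_{T,k}$ be the set of those $O\in\Oo$ for which there is a Borel map $F$ between path spaces with
$$E\Big[1\wedge\sup_{t\leq T}|X_t-F_t(\beta^O)|\Big]<1/k.$$
This set is open. Indeed, if $O^n\to O$, then $\beta^{O^n}\to\beta^O$ in probability. These processes all have the same law, so $F(\beta^{O^n})\to F(\beta^O)$ in probability by Lusin's theorem.

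To prove density, consider the processes $O$ equal to $O_j(X_{[0,t_j]})$ on $(t_j,t_{j+1}]$ for $0=t_0<\dots<t_N$, and to $I$ after $t_N$. Here each $O_j$ takes finitely many values and is continuous at almost every path of $X$. Such processes are dense in $\Oo$, because simple processes are dense and Borel sets can be approximated in measure by sets with negligible boundary. Given one of them, take $R^n$ and $Y^n$ from lemma \ref{track} and define
$$O^n_t=O_j(Y^n_{[0,t_j]})R^n_t\quad\hbox{for }t\in(t_j,t_{j+1}],\qquad O^n_t=R^n_t\quad\hbox{for }t>t_N.$$
Then $O^n\to O$. On $(t_j,t_{j+1}]$ we have
$$d\beta^{R^n}=O_j(Y^n_{[0,t_j]})^{-1}d\beta^{O^n},$$
and $Y^n_{[0,t_j]}$ is a function of $\beta^{R^n}_{[0,t_j]}$ because $\s_n$ is Lipschitz. By induction on $j$, the processes $\beta^{R^n}$ and $Y^n$ are functions of $\beta^{O^n}$. Therefore $O^n\in{\cal U}_{T,k}$ for large $n$.

By Baire's theorem, $\bigcap_{T,k}{\cal U}_{T,k}$ is a dense $G_\delta$. For $O$ in this set, $X$ is measurable with respect to $\beta^O$. The increments of $\beta^O$ after $t$ are independent of $\F_t$, so $X_t=E[X_t\,|\,\beta^O_{[0,t]}]$. Hence $\beta^O$ generates $\F$. \qed

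\section{The exponent $1/2$.}

\subsection{A sufficient condition.}

\begin{theo}\label{half} If $a$ has a modulus of continuity $o(\sqrt r)$ as $r\to0$, the filtration of the diffusion is Brownian, for every starting point and in every dimension.
\end{theo}

\pf By theorem \ref{main}, it suffices to prove cosiness. Let $\o(r)=o(\sqrt r)$ be a nondecreasing modulus for $\s$. Fix a small $r>0$ and put $\rho=1-r^2$. Let $\theta:\R^+\to[0,1]$ be continuous, equal to 0 on $[0,r]$ and to 1 on $[2r,\infty)$. For $z=y-x$, set
$$n=\frac{\s(x)^{-1}z}{|\s(x)^{-1}z|},\qquad\kappa(x,y)=\rho\big(I-2\theta(|z|)nn^*\big).$$
The function $\kappa$ is continuous and has norm at most $\rho$. So there is a $\rho$-coupling with $\kappa_t=\kappa(X_t,Y_t)$. The covariance of $Z$ is
$$\Sigma=(\s(x)-\s(y))^2+2\theta(|z|)\big(\s(x)nn^*\s(y)+\s(y)nn^*\s(x)\big)+O(r^2).$$
The vector $\s(x)n$ is parallel to $z$ and has norm at least $\La^{-1/2}$. Hence, for a unit vector $e$ orthogonal to $z$, and for every unit vector $e$ if $|z|\leq r$,
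$$e\cdot\Sigma e\leq\o(|z|)^2+Kr^2.$$
Moreover, if $\delta\leq\frac12$ is small enough, $\tr\Sigma\geq2/\La-Kr^2$ for $2r\leq|z|\leq\delta$.

Let $N$ be a $C^2$ function with $N(z)\geq|z|$, with equality for $|z|\geq1$, and let $V(z)=rN(z/r)-|z|^2$. For $|z|\geq r$, the Hessian of $rN(z/r)$ is $|z|^{-1}$ times the projection on $z^\perp$. The drift of $V(Z)$ is therefore at most
$$K\frac{\o(2r)^2+r^2}{r}\quad\hbox{if }|z|\leq2r,\qquad K\frac{\o(|z|)^2+r^2}{|z|}-\frac2\La+Kr^2\quad\hbox{if }2r\leq|z|\leq\delta.$$
We fix $\delta$ so that the second bound is negative for all small $r$. Let $\tau$ be the first time at which $|Z|=\delta$. Since $V(z)\geq|z|/2$ for $|z|\leq\delta$,
$$E|Z_{t\wedge\tau}|\leq Kr+Kt\,\frac{\o(2r)^2+r^2}{r}.$$
This tends to 0 with $r$. So $P(\tau\leq t)\to0$, and $Z_t\to0$ in probability. \qed

\subsection{Phase transitions for Weierstrass diffusions.}

Let $\o$ be a positive function on $(0,1]$ such that, for some $\nu>0$, $r^{-\nu}\o(r)$ is nondecreasing and $r^{\nu-1}\o(r)$ is nonincreasing. Define
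\begin{equation}\label{wei} s(x)=A+\sum_{i=1}^d\sum_{k\geq0}\o(2^{-k})\cos(2^kx_i),\qquad a=s^2I, \end{equation}
where $A$ is so large that $s\geq1$. Splitting the series at $2^k|x-y|=1$ gives
\begin{equation}\label{up} |s(x)-s(y)|\leq K\o(|x-y|)\qquad\hbox{for }|x-y|\leq1. \end{equation}
When $d=2$, the diffusion is the Brownian motion of the metric $s^{-2}dx^2$.

\begin{theo}\label{phase} The following holds for every starting point.
\begin{itemize}
\item If $d=1$, the diffusion has a strong realization if and only if $\int_0^1\o(r)^{-2}dr=\infty$.
\item If $d\geq2$ and $\o(r)=r^\alpha$ with $0<\alpha\leq\frac12$, the diffusion has no strong realization.
\item If $d\geq2$ and $\o(r)=r^\alpha$ with $\frac12<\alpha<1$, its filtration is Brownian, but the equation $dX=s(X)dB$ has no strong solution.
\end{itemize}
\end{theo}

In particular, theorem \ref{half} is sharp for $d\geq2$. The exponent $\frac12$ itself belongs to different phases for $d=1$ and for $d\geq2$. The proof rests on a bound that does not depend on the coupling.

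\begin{lem}\label{aver} There is $c>0$ such that every $\rho$-coupling, for every $\rho<1$, satisfies
$$E|Z_2|^2+E\int_0^2\frac{(s(X_t)-s(Y_t))^2}{\o(|Z_t|)^2}1_{0<|Z_t|\leq1}\,dt\geq c.$$
\end{lem}

\pf We first check that there are $K_0,c_0>0$ with the following property: for every $x$ and $0<|z|\leq1$, some $x'$ satisfies
\begin{equation}\label{low} |x'-x|\leq K_0|z|,\qquad|s(x'+z)-s(x')|\geq c_0\o(|z|). \end{equation}
Choose $i$ with $|z_i|\geq|z|/\sqrt d$ and $k$ with $1\leq2^k|z_i|<2$. Put $u(t)=s(x+te_i+z)-s(x+te_i)$. Let $\psi$ be a Schwartz function whose Fourier transform is supported in $(\frac12,2)$ and equals 1 at 1. It selects one frequency of $u$, so that
$$\Big|\int u(2^{-k}t)\psi(t)\,dt\Big|=\o(2^{-k})\,|\sin(2^{k-1}z_i)|\geq c\,\o(|z|).$$
By (\ref{up}), $|u|\leq K\o(|z|)$. The region $|t|>K_0$ thus contributes less than half of this lower bound when $K_0$ is large. This gives (\ref{low}).

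Let $\tau$ be a stopping time with $r=|Z_\tau|\in(0,\frac12]$, and take $x'$ as in (\ref{low}) for $(X_\tau,Z_\tau)$. For a small constant $\theta\leq\frac12$, set
$$\tau'=(\tau+r^2)\wedge\inf\{t\geq\tau:\ |Z_t-Z_\tau|\geq\theta r\}.$$
Since $\o(\theta r)\leq\theta^\nu\o(r)$, we can fix $\theta$ so that
\begin{equation}\label{good} |s(Y_t)-s(X_t)|\geq\tfrac12c_0\o(r)\qquad\hbox{if }t\in[\tau,\tau']\hbox{ and }|X_t-x'|\leq\theta r. \end{equation}

After $\tau$, the process $X$ is a Brownian motion run with a clock whose speed lies in $[1,\La]$. Given the past $\G_\tau$, this Brownian motion stays within distance $\theta r$ of $x'$ during the clock interval $[r^2/2,r^2]$ with probability at least $2p$, for a constant $p>0$. On that event, $X$ spends a time at least $r^2/(2\La)$ in this ball before $\tau+r^2$. Define
$$dQ_t=\tr\Sigma_t\,dt+\frac{(s(X_t)-s(Y_t))^2}{\o(|Z_t|)^2}1_{0<|Z_t|\leq1}\,dt.$$
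If $P(\tau'<\tau+r^2\,|\,\G_\tau)\geq p$, the first term contributes at least $p\theta^2r^2$ to $E[Q_{\tau'}-Q_\tau\,|\,\G_\tau]$. Otherwise, with conditional probability at least $p$, the above event occurs and $\tau'=\tau+r^2$. The second term then contributes at least $cr^2$, by (\ref{good}). In both cases,
\begin{equation}\label{step} E[Q_{\tau'}-Q_\tau\,|\,\G_\tau]\geq cr^2\geq c(\tau'-\tau). \end{equation}

Fix $\e>0$. Let $\tau_1$ be the first time at which $|Z|\in[\e,\frac12]$, and $\tau_{j+1}$ the first such time from $\tau_j'$ on. By continuity of $Z$, $\tau_j\to\infty$. The intervals $[\tau_j,\tau_j']$ with $\tau_j\leq1$ have disjoint interiors, lie in $[0,2]$, and cover $\{t\leq1:|Z_t|\in[\e,\frac12]\}$. Summing (\ref{step}) and letting $\e\to0$, we get
$$E\int_0^11_{0<|Z_t|\leq1/2}\,dt\leq KEQ_2.$$
Since $\rho<1$, the covariance of $Z$ is nondegenerate, and $Z$ spends no time at 0. The left side is therefore at least $1-4E|Z_2|^2$. As $E\int_0^2\tr\Sigma_t\,dt=E|Z_2|^2$, the lemma follows. \qed

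\noindent{\bf Proof of theorem \ref{phase}.} Write $\Delta_t=(s(X_t)-s(Y_t))^2$. Every $\rho$-coupling satisfies $\Sigma_t\geq\Delta_tI$. In each negative case, we bound the integral in lemma \ref{aver} by a moment of $Z_2$ of order at most 2. This contradicts proposition \ref{cosy}.

Let $d=1$. If $\int_0^1\o^{-2}=\infty$, pathwise uniqueness holds by \cite{yw}. Otherwise, Tanaka's formula shows that the local times of $Z$ satisfy $EL_2^z\leq E|Z_2|$. By the occupation formula,
$$E\int_0^2\frac{\Delta_t}{\o(|Z_t|)^2}1_{0<|Z_t|\leq1}\,dt\leq2E|Z_2|\int_0^1\frac{dr}{\o(r)^2}.$$

Let $d\geq2$. Apply It\^o's formula to $(|z|^2+\e)^{1/2}$ and keep only the directions orthogonal to $z$. As $\e\to0$, this gives
$$\frac{d-1}{2}\,E\int_0^2\frac{\Delta_t}{|Z_t|}1_{Z_t\neq0}\,dt\leq E|Z_2|.$$
For $\alpha\leq\frac12$ we have $\o(r)^2\geq r$ on $(0,1]$, and the second assertion follows.

For $\frac12<\alpha<1$, the filtration is Brownian by theorem \ref{half}. Suppose that $dX=s(X)dB$ has a strong solution. The couplings of proposition \ref{cosy} then have a scalar covariance $\Sigma_t=(\Delta_t+2(1-\rho)s(X_t)s(Y_t))I$. With $p=2-2\alpha$, the Laplacian of $(|z|^2+\e)^{p/2}$ is at least $p(d+p-2)(|z|^2+\e)^{-\alpha}$. Hence
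$$\frac{p(d+p-2)}2\,E\int_0^2\frac{\Delta_t}{|Z_t|^{2\alpha}}1_{Z_t\neq0}\,dt\leq E|Z_2|^p,$$
which gives the last contradiction. \qed

\section{Existence of a flow of maps.}

The rotation given by theorem \ref{main} depends on the whole past. Above the exponent $\frac12$, a square root depending only on the position is enough, at the price of more Brownian motions.

\begin{theo}\label{flow} Assume that $a$ is $\alpha$-H\"older with $\frac12<\alpha\leq1$. There is a H\"older continuous square root $v$, with $H$ finite dimensional, for which pathwise uniqueness holds in (\ref{sde}) from every starting point.
\end{theo}

\pf Fix $1<\xi<2\alpha$ and $\mu^2=1/(2\La)$. By Assouad's theorem \cite{as}, the circle $\R/\mathbb Z$ with its distance raised to the power $\xi/2$ has a bi-Lipschitz embedding $\psi$ in a Euclidean space. Scale it so that $|\psi|\leq\mu/2$, and put $\p=(\psi,\sqrt{\mu^2-|\psi|^2})$. Then $|\p|=\mu$ and
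$$c|t-t'|^\xi\leq|\p(t)-\p(t')|^2\leq K|t-t'|^\xi\qquad\hbox{for }|t-t'|\leq\tfrac12.$$
Let $\s_0=(a-\mu^2I)^{1/2}$, which is $\alpha$-H\"older. With independent Brownian motions $B,W^1,\dots,W^d$, our equation is
$$dX^i=(\s_0(X)\,dB)^i+\p(X^i)\cdot dW^i,\qquad1\leq i\leq d.$$
Its diffusion matrix is $a$. When $|Z|\leq\frac12$, the difference $Z$ of two solutions with the same noise has covariance
$$\Sigma={\rm diag}(D_1,\dots,D_d)+O(|Z|^{2\alpha}),\qquad c|Z_i|^\xi\leq D_i\leq K|Z_i|^\xi.$$

For small $\e>0$, let $n_j(z)=(z_j^2+\e^2|z|^2)^{1/2}$ and $N=\sum_jn_j$. Then $N$ is comparable to $|z|$, uniformly in $\e$. We have
$$0\leq\pa_i^2n_j\leq\frac\e{|z|}\quad(j\neq i),\qquad0\leq\pa_i^2n_i\leq\frac{2\e^2|z|^2}{n_i^3}.$$
Since $n_i\geq\max(|z_i|,\e|z|)$, it follows that
$$\sum_iD_i\,\pa_i^2N\leq K\e^{\xi-1}|z|^{\xi-1}.$$
For the largest coordinate of $z$ we have $|\pa_iN|\geq\frac12$. Hence $\sum_iD_i(\pa_iN)^2\geq c|z|^\xi$.

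Let $V=N^p$ with $0<p<1$. Since $\pa_i^2V=pN^{p-1}\pa_i^2N-p(1-p)N^{p-2}(\pa_iN)^2$, we can choose $\e$ and then $\delta$ so that
\begin{equation}\label{lyap} \tr(\Sigma D^2V)\leq-c|z|^{p+\xi-2}\qquad\hbox{for }0<|z|\leq\delta. \end{equation}
The term $O(|z|^{2\alpha})$ is absorbed here because $2\alpha>\xi$.

Take $p>2-\xi$. Let $\tilde V$ be a nonnegative $C^2$ function equal to $V$ outside the unit ball, and put $V_\eta(z)=\eta^p\tilde V(z/\eta)$. The drift of $V_\eta(Z)$ is at most $K\eta^{p+\xi-2}$ for $|z|\leq\eta$, and is negative for $\eta\leq|z|\leq\delta$. Let $\tau$ be the first time at which $|Z|=\delta$. If $Z_0=0$, letting $\eta\to0$ gives $EV(Z_{t\wedge\tau})=0$. Therefore $Z=0$. \qed

\begin{rk} With $p=2-\xi$, inequality (\ref{lyap}) shows that two solutions with close starting points meet in finite time with probability close to 1. The flow thus coalesces in every dimension. The isotropic Sobolev flows of \cite{lr} never do so for $d\geq4$.
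\end{rk}

\section{The one dimensional case.}

From now on $d=1$ and $a$ is only Borel. A square root is a function $v:\R\to H$ with $|v|^2=a$. The first result says that the choice of the noise brings no gain on the line.

\begin{theo}\label{intr} For each $x$, the following are equivalent: the diffusion has a strong realization; its filtration is Brownian; pathwise uniqueness holds for $dX=\s(X)dB$, $X_0=x$.
\end{theo}

For a general square root, put $D(x,z)=|v(x+z)-v(x)|^2$.

\begin{defi} The diagonal is {\rm insulating} if, for every bounded interval $I$, there are $r>0$ and functions $h_n\in H^1(I\times(-r,r))$ with values in $[0,1]$ such that
\begin{equation}\label{ins} \int_I\int_{-r}^r\Big[(h_n-\one)^2+(\pa_xh_n)^2+D\,(\pa_zh_n)^2\Big]dz\,dx\longrightarrow0. \end{equation}
\end{defi}

Replace $h_n$ by $\one+\psi(z)(h_n-\one)$, where $\psi$ is a cutoff equal to 1 near 0. This shows that $r$ plays no role, and that we may assume $h_n=\one$ outside any given strip around $z=0$.

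We use two conditions. Each is required for some $\delta,r_0>0$ and all $|x-y|\leq r_0$:
\begin{align*}
{\rm(P)}\qquad&C(x,y)\geq-(1-\delta)\s(x)\s(y),\\
{\rm(A)}\qquad&a(x)a(y)-C(x,y)^2\geq\delta\,|v(x)-v(y)|^2.
\end{align*}
Condition (P) says that $v(x)$ and $v(y)$ are not opposite. It holds for positive scalar coefficients, and it excludes Tanaka's equation. The angle condition (A) implies (P) with a smaller $\delta$, because $|v(x)-v(y)|^2\geq2/\La$ when $C(x,y)<0$. It holds when $a=1$ and $C$ is uniformly continuous, since then $1-C^2=\frac12(1+C)|v(x)-v(y)|^2$. It also holds when $v=(v_1,\e)$ with $v_1$ bounded and $\e>0$.

\begin{theo}\label{crit} a) Under (P), if the diagonal is insulating, pathwise uniqueness holds in (\ref{sde}) from every starting point.

b) Under (A), the following are equivalent: the diagonal is insulating; pathwise uniqueness holds from every starting point; there is a strong solution from every starting point.
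\end{theo}

\subsection{The two-point resolvent.}

A Borel function $\g(x,y)$ is called admissible if $|\g(x,y)|\leq\rho\,\s(x)\s(y)$ for some $\rho<1$. Set
$$L_\g=\tfrac12a(x)\pa_x^2+\g(x,y)\pa_x\pa_y+\tfrac12a(y)\pa_y^2.$$

\begin{lem}\label{pde} If $\g$ is admissible, there is $f\in W^{2,2}_{loc}(\R^2)$ such that $f-L_\g f=(y-x)_+$ a.e.\ and
$$0\leq f_y\leq1,\qquad-1\leq f_x\leq0,\qquad f_{xy}\leq0,\qquad0\leq f-(y-x)_+\leq\frac{K}{1+|y-x|},$$
where $K$ depends only on $\La$.
\end{lem}

The proof is in appendix A. We put $m_\g(x)=f(x,x)$. These functions are bounded and Lipschitz, uniformly in $\g$.

Consider a $\rho'$-coupling from $x$, for any $\rho'<1$, with $d\langle X,Y\rangle=\Gamma_tdt$. It\^o's formula applies to $f$, because the pair is uniformly nondegenerate (\cite{kr}, theorem 2.10.1). If $\Gamma_t-\g(X_t,Y_t)$ has a constant sign, localization and monotone convergence give
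\begin{equation}\label{comp} E\int_0^\infty e^{-t}(Z_t)_+dt=m_\g(x)+E\int_0^\infty e^{-t}\big(\Gamma_t-\g(X_t,Y_t)\big)f_{xy}(X_t,Y_t)\,dt. \end{equation}
The left side is thus at most $m_\g(x)$ if $\Gamma\geq\g$, and at least $m_\g(x)$ if $\Gamma\leq\g$.

\begin{lem}\label{glue} Let $\g$ be admissible, with $\g\leq\rho C$ for some $\rho\in[0,1)$. Two solutions $X,X'$ of (\ref{sde}) from $x$, with the same noise, satisfy
$$E\int_0^\infty e^{-t}|X_t-X'_t|\,dt\leq4m_\g(x).$$
\end{lem}

\pf Define $W^\rho$ by (\ref{ou}), with $W'$ independent of the given filtration. Let $\pi(w,\cdot)$ be the conditional law of a weak solution from $x$ given its noise. Draw $Y$ from $\pi(W^\rho,\cdot)$, conditionally independently of everything else. As in the proof of the Yamada--Watanabe theorem, $\pi$ is nonanticipating. So $(W,W')$ remains a white noise in the enlarged filtration, and $Y$ solves (\ref{sde}) with the noise $W^\rho$.

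Both $(X,Y)$ and $(X',Y)$ are then $\rho$-couplings with $\Gamma=\rho C\geq\g$. Since $E|Z_t|=2E(Z_t)_+$, the result follows from (\ref{comp}) and the triangle inequality. \qed

\noindent{\bf Proof of theorem \ref{intr}.} Under pathwise uniqueness, $X$ and $B$ generate the same filtration, and a Brownian filtration gives a strong realization. Conversely, a strong realization gives $\rho_n$-couplings with $Z\to0$. They satisfy $\Gamma\leq\g_n$, where $\g_n(x,y)=\rho_n\s(x)\s(y)$. By (\ref{comp}), $m_{\g_n}(x)\to0$. Lemma \ref{glue} with $v=\s$ gives pathwise uniqueness. \qed

\subsection{The energy estimate.}

We now use the coordinates $(x,z)$, with $z=y-x$. In this subsection $\pa_x$ is taken at fixed $z$. Then $L_\g=\frac12a(x)(\pa_x^2+2p\,\pa_x\pa_z+q\,\pa_z^2)$, where
$$p=\frac{\g-a(x)}{a(x)},\qquad q=\frac{a(x)+a(y)-2\g}{a(x)},\qquad q-p^2=\frac{a(x)a(y)-\g^2}{a(x)^2}.$$
The main point is that $g=\pa_zf$ solves an equation in divergence form. Let $\p\in H^1$ have compact support. Multiply the equation for $f$ by $2\p_z/a(x)$, integrate, and use $\int f_{xx}\p_z=\int g_x\p_x$. This gives
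\begin{equation}\label{div} \int g_x\p_x+(2pg_x+qg_z)\p_z=2\int\frac{(\one-g)\p}{a(x)}. \end{equation}
By lemma \ref{pde}, $0\leq g\leq1$ and
\begin{equation}\label{mass} \int_{-\infty}^0g\,dz=\int_0^\infty(1-g)\,dz=m_\g(x). \end{equation}

For fixed $\g$, equation (\ref{div}) is uniformly elliptic. Apply Caccioppoli's inequality to $g-\one$ on unit squares in $\{|z|\geq1\}$ and use (\ref{mass}). We obtain $\nabla g\in L^2(I\times\R)$ for every bounded $I$. Consequently, if $\psi$ is a cutoff equal to 1 near 0 and we insert $\psi(z/R)$ in a bounded test function, the term containing $\psi'$ is $O(R^{-1/2})$. We shall let $R\to\infty$ in this way twice.

Let $\chi\in C_c^\infty(I)$ be nonnegative, and take $\p=\chi(x)\psi(z/R)(2g-1)$. Since $(2g-1)g_x=-\pa_x(g(1-g))$, we find in the limit
$$2\int\chi\,(g_x^2+2pg_xg_z+qg_z^2)=2\int\frac{\chi\,(\one-g)(2g-1)}{a(x)}-\int\chi''g(1-g).$$
Now $g(1-g)\leq|g-\one|$. By (\ref{mass}),
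\begin{equation}\label{en} \int\chi\,(g_x^2+2pg_xg_z+qg_z^2)\leq K_\chi\int_Im_\g(x)\,dx, \end{equation}
where $K_\chi$ does not depend on $\g$.

We apply this with $\g=\rho C_*$ and $\rho\in[\frac12,1)$, where $C_*$ is a function with $|C_*|\leq\s(x)\s(y)$ such that, on the strip $|z|\leq r_0$,
\begin{equation}\label{star} 0\leq a(x)+a(y)-2C_*\leq KD,\qquad a(x)a(y)-C_*^2\geq cD. \end{equation}
The identities
\begin{align*}
a(x)q&=a(x)+a(y)-2C_*+2(1-\rho)C_*,\\
a(x)^2(q-p^2)&=\rho^2\big(a(x)a(y)-C_*^2\big)+(1-\rho^2)a(x)a(y)
\end{align*}
show that $q$ and $q-p^2$ are both comparable to $D+1-\rho$ on the strip. Hence $p^2\leq(1-c)q$ there, and (\ref{en}) implies
\begin{equation}\label{en2} \int_{|z|\leq r_0}\chi\,\big(g_x^2+(D+1-\rho)g_z^2\big)\leq K_\chi\int_Im_\g(x)\,dx, \end{equation}
uniformly in $\rho$.

\medskip
\noindent{\bf Proof of theorem \ref{crit} a).} Let $C_*=C-\lambda D1_{|z|\leq r_0}$, with $\lambda>0$ small. By (P), on the strip we have $\s(x)\s(y)+C_*\geq c$ and $\s(x)\s(y)-C_*\geq\lambda D$. Also $a(x)+a(y)-2C_*=(1+2\lambda)D$. So (\ref{star}) holds. Write $m_\rho$ for $m_{\rho C_*}$.

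Let $\chi\in C_c^\infty(I)$, and let $h$ be one of the functions in (\ref{ins}), with $h=\one$ for $|z|\geq r_0$. In (\ref{div}) take $\p=\chi(x)(1-h)\psi(z/R)$. Integrate the term containing $\chi'$ by parts and let $R\to\infty$:
$$-\int\chi''g(1-h)+\int\chi'gh_x-\int\chi\big(g_xh_x+(2pg_x+qg_z)h_z\big)=2\int\frac{\chi\,(\one-g)(1-h)}{a(x)}.$$
In the first and last terms, replace $1-h$ by $1_{z<0}$ and use (\ref{mass}). For the third term use $p^2\leq q$, the Cauchy--Schwarz inequality, and (\ref{en2}) on a larger interval. The right side of (\ref{en2}) is bounded uniformly in $\rho$. We obtain
$$\left|\int\Big(\frac{2\chi}a-\chi''\Big)m_\rho\,dx\right|^2\leq K\int_I\int_{-r_0}^{r_0}\Big[(h-\one)^2+h_x^2+(D+1-\rho)h_z^2\Big].$$
Let $\rho\to1$, and then let $h$ run through the sequence $h_n$. Every locally uniform limit $m$ of $m_\rho$ satisfies $m''=2m/a$ in the sense of distributions. It is nonnegative, hence convex, and it is bounded. So it is constant, and the equation forces $m=0$. Thus $m_\rho\to0$ everywhere. Since $\rho C_*\leq\rho C$, lemma \ref{glue} concludes the proof. \qed

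\noindent{\bf Proof of theorem \ref{crit} b).} It remains to show that strong existence implies (\ref{ins}). Under (A), the function $C_*=C$ satisfies (\ref{star}). The couplings of proposition \ref{cosy} have $\Gamma=\rho C$. So (\ref{comp}) gives $m_{\rho C}(x)\to0$ for every $x$, and the convergence is bounded. By (\ref{mass}) and (\ref{en2}), the corresponding functions $g$ satisfy (\ref{ins}) as $\rho\to1$. \qed

\section{Examples on the line.}

\begin{cor}\label{test} Assume (P). Suppose that, for every bounded interval $I$ and every $r>0$,
\begin{equation}\label{osg} \int_0^r\frac{dz}{\int_I|v(x+z)-v(x)|^2dx}=\infty. \end{equation}
Then pathwise uniqueness holds in (\ref{sde}).
\end{cor}

\pf Let $d(z)$ be the denominator in (\ref{osg}), and $G(z)=\int_0^z(d(u)+\e)^{-1}du$. Let $h$ equal 0 for $z\leq0$, $G(z)/G(r)$ for $0\leq z\leq r$, and 1 for $z\geq r$. The integral in (\ref{ins}) is at most $r|I|+1/G(r)$. Let $\e\to0$ and then $r\to0$. \qed

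For uniformly elliptic coefficients, (\ref{osg}) contains the condition of Yamada and Watanabe. It also holds whenever $d(z)=O(z)$. This covers bounded variation \cite{na}, finite quadratic variation \cite{lg}, the space $H^{1/2}$ \cite{cj}, and the perturbed Tanaka equation \cite{pr}. By theorem \ref{phase}, it cannot be weakened for Weierstrass coefficients. For example, with $A$ large,
$$\s(x)=A+\sum_{k\geq1}k^b\,2^{-k/2}\cos(2^kx)$$
has a modulus comparable to $\sqrt r\log^b(K/r)$. The proof of theorem \ref{phase} applies, and the diffusion has a strong realization exactly when $b\leq\frac12$.

If $\s$ is positive and has period 1, then $d(z)=2\sum_k|\hat\s_k|^2(1-\cos2\pi kz)$ for $I=[0,1]$. By the Chung--Fuchs criterion, (\ref{osg}) says that {\em the random walk on $\mathbb Z$ with step law proportional to $|\hat\s_k|^2$ is recurrent}. Recurrent walks can have arbitrarily heavy tails \cite{sh}. Accordingly, no lower bound on the oscillations of $\s$ can force non-uniqueness.

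\begin{cor}\label{rough} Let $\o$ be nondecreasing, with $\o(0+)=0$. There is a continuous periodic function $\s\geq1$ whose oscillation on every short enough interval, of length $r$, is at least $\o(r)$, and for which $dX=\s(X)dB$ is pathwise unique.
\end{cor}

\pf We take $\s=2+\sum_{k\geq1}b_k\cos(2\pi n_kx)$, with $b_1=\frac12$, $0<b_{k+1}\leq b_k/8$, and increasing integers $n_k$. Then $d(z)=\sum_kb_k^2(1-\cos2\pi n_kz)$.

Suppose that $b_1,\dots,b_k$ and $n_1,\dots,n_{k-1}$ have been chosen. The first $k-1$ terms of $d(z)$ add up to at most $M_kz^2$, and the terms after the $k$-th add up to at most $3b_{k+1}^2$. Choose $b_{k+1}$ so small that
$$\int_0^{1/k}\int_0^1\frac{d\theta\,dz}{M_kz^2+b_k^2(1-\cos2\pi\theta)+3b_{k+1}^2}>k.$$
This is possible because the integral diverges for $b_{k+1}=0$. By periodic averaging, $\int_0^{1/k}dz/d(z)>k$ as soon as $n_k$ is large. We also require $\o(1/n_k)\leq b_{k+1}$ and $2\pi n_{k-1}/n_k\leq b_k/4$. Then (\ref{osg}) holds, and so does pathwise uniqueness.

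On an interval of length $1/n_k$, the $k$-th term of $\s$ oscillates by $2b_k$. The earlier terms oscillate by at most $b_k/4$, and the later ones by at most $2b_k/7$. So for $1/n_k\leq r\leq1/n_{k-1}$, the oscillation on any interval of length $r$ is at least $b_k\geq\o(r)$. \qed

\begin{rk} Let $v$ be any bounded Borel function and let $\e>0$. By theorem \ref{crit} b), the equation $dX=v(X)dB+\e\,dB'$ is pathwise unique from every point if and only if the diagonal is insulating for $v$. The answer therefore does not depend on $\e$. If $v$ is bounded below by a positive constant, it implies pathwise uniqueness for $\e=0$. We do not claim the converse of this last implication.
\end{rk}

\appendix
\section{Proof of lemma \ref{pde}.}

Here we use the coordinates $(x,y)$. Mollify $a$ with a kernel $\eta_n$ and $\g$ with $\eta_n\otimes\eta_n$. By the Cauchy--Schwarz inequality, the smooth coefficients $a_n,\g_n$ are admissible with the same $\rho$ and $\La$. Let $\phi_n$ be smooth and convex, and equal to $z_+$ for $|z|\geq1/n$. For the diffusion $(X,Y)$ with these coefficients, put
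$$u(t,x,y)=E_{x,y}[\phi_n(Y_t-X_t)].$$
This function is smooth, and its spatial derivatives are bounded on bounded time intervals.

Differentiate the backward equation. Since $a_n(x)$ does not depend on $y$, the function $g=u_y$ solves
$$\pa_tg=\tfrac12a_n(x)g_{xx}+\pa_y\big(\g_ng_x+\tfrac12a_n(y)g_y\big).$$
There is no term of order zero, so $0\leq u_y\leq1$ by the maximum principle. In the same way, $-1\leq u_x\leq0$. The function $w=u_{xy}$ solves
$$\pa_tw=\tfrac12\pa_x(a_n(x)w_x)+\tfrac12\pa_y(a_n(y)w_y)+\pa_x\pa_y(\g_nw),\qquad w(0)=-\phi_n''(y-x).$$
This is a linear parabolic equation with bounded coefficients, so $w\leq0$.

Next, $Z$ is a martingale starting from $z=y-x$, with $E(Z_t-z)^2\leq4\La t$. By Jensen's inequality and elementary bounds on the positive part,
$$0\leq E(Z_t)_+-z_+\leq\min\Big(E|Z_t-z|,\ \frac{E(Z_t-z)^2}{4|z|}\Big).$$
Therefore $f_n=\int_0^\infty e^{-t}u(t)\,dt$ solves the resolvent equation with right side $\phi_n(y-x)$. It satisfies the inequalities of the lemma, the last one up to an error $O(1/n)$.

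The function $\pa_yf_n$ is a bounded solution of a divergence form equation with a bounded right side, and the ellipticity constants do not depend on $n$. By Caccioppoli's inequality, it is bounded in $H^1_{loc}$. The resolvent equation then bounds $\pa_x^2f_n$ in $L^2_{loc}$. A subsequence of $f_n$ converges locally uniformly, and weakly in $W^{2,2}_{loc}$. The coefficients converge boundedly and almost everywhere, so the limit has all the required properties. \qed

\end{document}
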